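\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{bookman}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{xmpl}[thm]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}
\newcommand{\tO}{\mathsf{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Toric singularities and local uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}
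\maketitle

\begin{abstract}
   Zariski's local uniformization problem asks for a regular model of a function field along a given valuation. In
   characteristic $p$ it has been solved in dimension at most three and, in every dimension, for valuations of
   transcendence defect zero. This paper will solve it in every dimension for valuations of transcendence defect at
   most two, over any ground field of finite $p$-degree. Weighted blow-ups are used to center the valuation on a
   toric singularity in the sense of Kato, which is then resolved combinatorially.
\end{abstract}

\tableofcontents

\section*{Conventions and Notation}

Rings are commutative. Throughout, $k$ is a field of characteristic $p>0$ with $[k:k^p]<\infty$, $K$ is a finitely
generated extension of $k$, and $\nu$ is a valuation of $K$ that is trivial on $k$.

\begin{list}{}{\setlength{\itemindent}{0pt}\setlength{\leftmargin}{0.9in}\setlength{\labelwidth}{0.8in}}
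   \item[$\O_\nu$, $k\nu$ \hfill] the valuation ring and the residue field of $\nu$.
   \item[$r$ \hfill] the rational rank of $\nu$, that is, the dimension of $\Gamma_\Q$, the value group tensored
      with $\Q$.
   \item[$\delta$ \hfill] the transcendence defect, $\delta=\delta(\nu)=\trdeg_kK-r-\trdeg_kk\nu$. It is
      nonnegative by Abhyankar's inequality.
   \item[$x^u$ \hfill] the monomial $x_1^{u_1}\cdots x_r^{u_r}$. For $u\in\Q^r$ we put
      $\langle u,\nu(x)\rangle=\sum u_i\nu(x_i)$.
   \item[$F\sim G$ \hfill] $F-G$ is a $p$th power.
   \item[$\partial_j$ \hfill] the partial derivative with respect to $Y_j$.
\end{list}

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Toric singularities can be resolved in every characteristic, because their resolution is a matter of subdividing
cones. Kato~\cite{kK94} showed that they can also be recognized without a torus action or a base field: it is enough
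that the quotient of a local ring by an ideal of monomials be regular of the expected dimension.
Thompson~\cite{hT03} extended this theory to schemes that are not normal. One would like to use it to resolve
arbitrary singularities, by first making them toric. Teissier~\cite{bT14} has pursued this idea one valuation at a
time, and that is also our setting.

We say $\nu$ admits \emph{local uniformization} if every finite subset of $\O_\nu$ lies in a regular local ring that
is essentially of finite type over $k$, has fraction field $K$, and is dominated by $\O_\nu$. Zariski~\cite{oZ40}
proved this in characteristic zero. In characteristic $p$ it is due to Abhyankar~\cite{sA56} for surfaces and to
Cossart and Piltant~\cite{CP08,CP09,CP19} for threefolds. In arbitrary dimension it is known when $\delta=0$, by work
of Knaf and Kuhlmann~\cite{KK05}, Temkin~\cite{mT13}, Teissier~\cite{bT14} and Cutkosky~\cite{sC22}. Beyond
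$\delta=0$, the results we know of assume that $K$ lies in the completion of a subfield with
$\delta=0$~\cite{KK09}, assume the absence of ramification defect~\cite{CM19}, or replace $K$ by a finite
extension~\cite{KK09,mT13}. Varieties with a torus action of complexity at most three are resolved in~\cite{gM26}.
(The general problem is the subject of the preprint~\cite{cT26}, which we neither use nor assess.) We prove the
following.

\begin{main}
   If $\delta(\nu)\leq2$, then $\nu$ admits local uniformization.
\end{main}

There is no hypothesis on the dimension, on $p$, on the rank, or on ramification, and neither the value group nor the
residue field need be finitely generated. In dimension $n$ the theorem covers every valuation of rational rank at
least $n-2$. In dimension four it leaves only the valuations whose value group lies in $\Q$ and whose residue field is
algebraic over $k$. In dimension three it covers all valuations, so we obtain a new proof of the local uniformization
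theorem of~\cite{CP09}; the resolution theorems of Cossart and Piltant are not used. We prove nothing for
$\delta\geq3$ or in mixed characteristic, and we make no claim about global resolution.

Here is the method. Temkin's inseparable local uniformization theorem~\cite{mT13}, the one deep result we quote,
reduces the problem to equations $z^p=f$ over a regular local ring. We divide the parameters of this ring into $r$
parameters $x$ with independent values and $\delta$ others, and we look only at the restriction of $f$ to $x=0$,
modulo $p$th powers. This is a germ in $\delta$ variables, however large $r$ may be. A suitable weighted blow-up
replaces the germ by a deformation of its own initial form by terms of lower degree. For $\delta\leq2$ we construct a
well-ordered rank that drops under every such deformation except a translation. A translation can be carried out
without blowing up, and it can occur only finitely often in a row.

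Several of these ideas have a history. The use of Perron's algorithm is Zariski's, and our translations are a form of
Hironaka's preparation of characteristic polyhedra~\cite{hH67}. Weighted centers were used by Panazzolo~\cite{dP06},
McQuillan~\cite{mM20}, and Abramovich, Temkin and W{\l}odarczyk~\cite{ATW24} in characteristic zero, and by
Abramovich, Quek and Schober~\cite{AQS25} for plane curves in any characteristic. Like W{\l}odarczyk~\cite{jW22}, we
carry a torus action in place of a stack structure. Functions on surfaces modulo $p$th powers were studied by
Giraud~\cite{jG83}, and the possible increase of their order by Moh~\cite{tM87}. The reduction to rank one is that of
Novacoski and Spivakovsky~\cite{NS14}.

Section~\ref{S:prelim} gathers the algebra we need. Section~\ref{S:charts} introduces charts and relates them to
toric singularities. Section~\ref{S:germs} constructs the rank, and Section~\ref{S:lu} proves the Main Theorem.

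\section{Preliminaries}\label{S:prelim}

\subsection{Graded Rings}\label{S:graded}

From here through Section~\ref{S:degree_p}, every ring is graded by a free abelian group of finite rank, possibly
zero. We call the degree of an element in this grading its \emph{character}, and we keep the word ``degree'' for
polynomials. Every element we mention has a single character, and only elements of the same character are added.
Ideals are graded, and derivations shift characters by a constant. The words \emph{field}, \emph{local} and
\emph{localization} are meant in the graded sense; see~\cite[\S1]{mT04}. Thus a Laurent polynomial ring over an
ordinary field, graded by its exponents, is a field. A local ring is \emph{regular of dimension $n$} if its ordinary
localization at the maximal ideal is. Nothing is lost by reading Section~\ref{S:germs} with the zero grading, since
each operation performed there respects characters.

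All our fields $L$ are finite over $L^p$. Division with remainder, unique factorization and the Chinese remainder
theorem hold in $L[Y]$ with the usual proofs. If $c\in L$ is not a $p$th power, then $c$ is part of a $p$-basis, so
some derivation $\partial$ of $L$ has $\partial c=1$. We let derivations of $L$ act on polynomials through their
coefficients. We will use the following consequence.
\begin{equation}\label{E:separable}
   \text{If $\pi\in L[Y]$ is separable and $c\in L\setminus L^p$, then $c$ is not a $p$th power modulo $\pi$.}
\end{equation}
Indeed, the derivation $\pi'\partial-(\partial\pi)\frac{d}{dY}$ kills $\pi$ and takes $c$ to $\pi'$.

A \emph{point} of $L[Y_1,\ldots,Y_\delta]$ is a prime ideal $Q$ whose quotient is finite over $L$. It is
\emph{rational} if the quotient is $L$. The local ring at a point is regular of dimension $\delta$.

\subsection{Monomials}

\begin{lemma}\label{L:expansion}
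   Let $S$ be a regular local ring with a regular system of parameters $t$. Every nonzero $f\in S$ is a finite sum of
   units times distinct monomials in $t$.
\end{lemma}

\begin{proof}
   In the ordinary localization of $S$ there is a smallest monomial ideal containing $f$
   \cite[Proposition~2.1]{CP19}. A graded ideal of $S$ is contracted from this localization. So $f$ is an $S$-linear
   combination of the minimal generators of that ideal. The coefficients are units, by minimality of the ideal.
\end{proof}

We call such a sum an \emph{expansion} of $f$. If the $t_i$ are given positive real weights, the least weight of a
term is a valuation $v(f)$, the \emph{monomial valuation} with these weights. Its associated graded ring is a
polynomial ring over the residue field, and the terms of least weight give the \emph{initial form} of $f$. By the
Leibniz rule, every derivation $D$ of $S$ satisfies
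\begin{equation}\label{E:leibniz}
   v(Df)\geq v(f)-\max_i v(t_i).
\end{equation}

\begin{lemma}\label{L:perron}
   Let $M$ be a lattice, let $w:M\to\R$ be a homomorphism, and let finitely many elements of $M$ with $w>0$ be given.
   Then $M$ has a basis on which $w\geq0$ and whose $\N$-span contains the given elements.
\end{lemma}

\begin{proof}
   The functionals that are nonnegative on the given elements form a rational polyhedral cone with $w$ in its
   interior. Subdivide it into unimodular cones, choose a maximal one containing $w$, and take the dual basis.
\end{proof}

\subsection{Inseparable Local Uniformization}

We use Temkin's theorem in the form that also makes a given divisor monomial.

\begin{thm}\emph{\cite[Theorems~1.3.2 and~1.5.1]{mT13}}\label{T:temkin}
   Let $\Sigma$ be a finite set of nonzero elements of $\O_\nu$. There are finite purely inseparable extensions $l/k$
   and $\widetilde K/lK$ and a regular local ring $R$, essentially of finite type over $l$ with fraction field
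   $\widetilde K$, such that the extension of $\nu$ dominates $R$ and every element of $\Sigma$ is a unit times a
   monomial in one regular system of parameters of $R$.
\end{thm}

\section{Charts}\label{S:charts}

In this section $\nu$ has rank one, so $\Gamma_\Q\subset\R$.

\subsection{Definition of a Chart}

Let $\Lambda$ be a lattice and let $\chi:\Lambda\to\Gamma_\Q$ be a homomorphism. The group algebra
$K[\Lambda]=\bigoplus_\gamma KT^\gamma$ is a field in the graded sense. We extend $\nu$ to it by
$\nu(aT^\gamma)=\nu(a)+\chi(\gamma)$.

\begin{defn}\label{D:chart}
   A \emph{chart} of $K$ consists of such a pair $(\Lambda,\chi)$, a local ring $(S,\m,\kappa)$ with fraction field
   $K[\Lambda]$, and elements $x_1,\ldots,x_r\in\m$, subject to three conditions.
   \begin{itemize}
      \item[(i)] $S$ is the localization, at the center of $\nu$, of a finitely generated $k$-algebra on which
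         $\nu\geq0$.
      \item[(ii)] $k\nu$ is algebraic over the character zero part $\kappa_0$ of $\kappa$, and the characters of the
         units of $S$ form a subgroup of finite index in $\Lambda$.
      \item[(iii)] The $\nu(x_i)$ form a basis of $\Gamma_\Q$, and $\m=(x_1,\ldots,x_r,y_1,\ldots,y_\delta)$ for some
         elements $y_j$.
   \end{itemize}
   The \emph{fiber} of the chart is $S/(x)$. A chart $(S',x')$ \emph{follows} $(S,x)$ if $S\subseteq S'$ and each
   $x_i$ is a unit times a monomial in $x'$.
\end{defn}

By (ii), the residue field of $\nu$ on $K[\Lambda]$ is algebraic over $\kappa$, and the dimension of $S$ is
\[
   (\trdeg_kK+\rank\Lambda)-(\trdeg_kk\nu+\rank\Lambda)=r+\delta.
\]
So $S$ is regular and $(x,y)$ is a regular system of parameters.

\subsection{Weighted Blow-ups of Charts}

Let $S$ be a chart with parameters $(x,y)$. Choose $b_j\in\Gamma_\Q$ with $0<b_j\leq\nu(y_j)$, and write
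$b_j=\langle\beta_j,\nu(x)\rangle$ with $\beta_j\in\Q^r$. Let $v$ be the monomial valuation with $v(x_i)=\nu(x_i)$ and
$v(y_j)=b_j$. Then $\nu\geq v$ on $S$.

\begin{lemma}\label{L:blowup}
   Let $f\in S$ be nonzero, with initial form $\sum c_{uw}X^uY^w\in\kappa[X,Y]$ for $v$. There is a chart $S'$
   following $S$ with these properties.
   \begin{itemize}
      \item[(1)] Its fiber is $L[Y_1,\ldots,Y_\delta]_Q$, where $L=\kappa[\tau_1^{\pm1},\ldots,\tau_r^{\pm1}]$ and $Q$
         is a point.
      \item[(2)] $y_j$ is $Y_j$ times a monomial in $x'$, and $Y_j\in Q$ if and only if $b_j<\nu(y_j)$.
      \item[(3)] $f=\mu^pf'$, where $\mu$ is a Laurent monomial in $x'$ and $f'\in S'$ has image
         $\sum c_{uw}\tau^uY^w$ in the fiber.
      \item[(4)] The grading group is $\Lambda\oplus\Z^r$. For some integer $N>0$, the $\Z^r$-components of the
         characters of $\kappa$, $\tau^u$ and $Y_j$ are $0$, $-Nu$ and $-N\beta_j$.
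   \end{itemize}
\end{lemma}

\begin{proof}
   Write $v(f)=\langle u_0,\nu(x)\rangle$, and choose $N$ with $N\beta_j\in\Z^r$ and $Nu_0\in p\Z^r$. Adjoin new
   Laurent variables $\xi_1,\ldots,\xi_r$ to $K[\Lambda]$, with the standard basis of $\Z^r$ as characters and with
   $\nu(\xi_i)=\nu(x_i)/N$. Put
   \[
      \tau_i=x_i/\xi_i^N,\qquad Y_j=y_j/\xi^{N\beta_j},\qquad f'=f/\xi^{Nu_0}.
   \]
   A term $x^uy^w$ in an expansion of $f$ contributes $\tau^uY^w$ times a Laurent monomial in $\xi$ to $f'$. The value
   of this monomial is $v(x^uy^w)-v(f)\geq0$. If the value is zero the monomial is $1$, because the $\nu(\xi_i)$ are
   independent. By Lemma~\ref{L:perron}, the Laurent monomials in $\xi$ have a basis $x'_1,\ldots,x'_r$ of positive
   value such that these finitely many monomials, the $\xi_i$, and the $\xi^{N\beta_j}$ are monomials in $x'$.

   Let $S'$ be the localization of $B=S[\tau^{\pm1},x',Y]$ at the center of $\nu$. Conditions (i) and (ii) of
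   Definition~\ref{D:chart} hold. Since $\m B\subseteq(x')$, the ring $B/(x')$ is a quotient of $L[Y]$, and the center
   of $\nu$ determines a point $Q$ of $L[Y]$. So the maximal ideal of $S'$ is generated by $x'$ and $\delta$ other
   elements, and $S'$ is a chart. Its fiber is a $\delta$-dimensional quotient of $L[Y]_Q$, hence equal to it. The
   remaining assertions hold by construction.
\end{proof}

\subsection{From Charts to Toric Singularities}

The character zero part of a chart is a local ring of $K$. It need not be regular, but it has a toric singularity.

\begin{prop}\label{P:descent}
   Let $S$ be a chart of $K$. Its character zero part $S_0$ is essentially of finite type over $k$, has fraction field
   $K$, and is log regular. It lies in a regular local ring $R\subset K$, essentially of finite type over $k$ and
   dominated by $\O_\nu$. Moreover $R$ has a regular system of parameters with the following property: an element of
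   $K$ that is a unit times a monomial in $x$ in $S$ is a unit times a monomial in these parameters in $R$.
\end{prop}

\begin{proof}
   Let $\Lambda_1$ be the group of characters of units. It is free, so there is a homomorphism $s$ from $\Lambda_1$ to
   the units of $S$ such that $s(\gamma)$ has character $\gamma$. Write $S$ as a localization of a finitely generated
   algebra $B$ containing the image of $s$. Then $B_0$ is finitely generated, by Gordan's lemma, and $S_0$ is a
   localization of $B_0$. Every element of $K$ is a quotient $a/b$ of elements of $S$. Multiplying $a$ and $b$ by a
   power of $b$ and by a unit makes their character zero, so $K$ is the fraction field of $S_0$. The residue field of
   $S_0$ is $\kappa_0$, so $\dim S_0=r+\delta$.

   Take the Laurent monomials in $(x,y)$ whose character $\gamma$ lies in $\Lambda_1$, and divide each by $s(\gamma)$.
   The results form a lattice $M\subset K^*$ of rank $r+\delta$. Those with nonnegative exponents form a finitely
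   generated saturated monoid $P$ with $P^{gp}=M$. By Lemma~\ref{L:expansion}, the maximal ideal of $S_0$ is generated
   by $P^+=P\setminus\{1\}$. Thus $S_0/(P^+)$ is a field and $\dim S_0=\rank P^{gp}$. These are the conditions for log
   regularity in \cite{kK94,hT03}.

   By Lemma~\ref{L:perron}, $M$ has a basis $t_1,\ldots,t_{r+\delta}$ in $\O_\nu$ such that $P$ consists of monomials
   in $t$. Say $t_1,\ldots,t_a$ are the ones of positive value. Then $P^+\subset(t_1,\ldots,t_a)S_0[t]$, so
   $S_0[t]/(t_1,\ldots,t_a)$ is a quotient of $\kappa_0[t_{a+1},\ldots,t_{r+\delta}]$. Let $R$ be the localization of
   $S_0[t]$ at the center of $\nu$. Its maximal ideal is generated by $t_1,\ldots,t_a$ and at most $r+\delta-a$ other
   elements, and its dimension is $r+\delta$. So $R$ is regular and $t_1,\ldots,t_a$ are among its parameters.
   Finally, an element of $K$ that is a unit times a monomial in $S$ is a unit of $S_0$ times an element of $P$.
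\end{proof}

\section{Plane Germs Modulo $p$th Powers}\label{S:germs}

No valuation appears in this section. The letter $L$ denotes a field.

\subsection{Two Lemmas on Polynomials}

In both lemmas $\pi$ is a monic squarefree polynomial in one variable, of degree $e\geq1$.

\begin{lemma}\label{L:one}
   Suppose $h\in L[Y]$ is not a $p$th power but is a $p$th power modulo $\pi^M$.
   \begin{itemize}
      \item[(1)] $ep\lfloor M/p\rfloor\leq\deg h$.
      \item[(2)] If $e\geq2$ and $\deg h\geq2$, then $M<\deg h$.
   \end{itemize}
\end{lemma}

\begin{proof}
   (1) Put $j=\lfloor M/p\rfloor$. We can write $h\equiv\Phi^p\bmod\pi^{pj}$ with $\deg\Phi<ej$. Then $h-\Phi^p$ is a
   nonzero multiple of $\pi^{pj}$, and $\deg\Phi^p<epj$.

   (2) Suppose $M\geq\deg h$. If $h'\neq0$, then $\pi^{M-1}$ divides $h'$, so $2(\deg h-1)\leq\deg h-1$. If $h'=0$,
   then $p$ divides $\deg h$, and (1) gives $2\deg h\leq\deg h$. Both are false.
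\end{proof}

\begin{lemma}\label{L:monic}
   Let $n\geq1$ and let $H=Y_2^n+\sum_{i=1}^nb_i(Y_1)Y_2^{n-i}$ with $\deg b_i\leq id$.
   \begin{itemize}
      \item[(1)] $H$ has order at most $n$ at every point $Q$. If the order is $n$, then
         $Q=(\pi(Y_1),Y_2-\varphi(Y_1))$ for some $\pi$ and $\varphi$, and $H\equiv(Y_2-\varphi)^n\bmod\pi$.
      \item[(2)] Suppose $H\in(\pi(Y_1)^s,Y_2-\varphi(Y_1))^n$, where $s$ is an integer with $es>d$. Then
         $H=(Y_2-\psi)^n$, where $\psi$ is the remainder of $\varphi$ modulo $\pi^s$, and $\deg\psi\leq d$.
      \item[(3)] A nonzero polynomial of total degree at most $n$ has order at most $n$ at every point $Q$. If the
         order is $n$ and $Q$ is not rational, then the polynomial is a constant times $\ell^n$, where $\ell$ has
         degree one and depends only on $Q$.
   \end{itemize}
\end{lemma}

\begin{proof}
   (1) Let $\pi$ generate $Q\cap L[Y_1]$. Modulo $\pi$, the ideal $Q$ is generated by an irreducible polynomial in
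   $Y_2$, and $H$ is monic of degree $n$.

   (2) In the expansion of $H$ in powers of $Y_2-\psi$, the coefficient of $(Y_2-\psi)^{n-i}$ is divisible by
   $\pi^{is}$ and has degree at most $i\max(d,\deg\psi)<ies$. So it vanishes for $i\geq1$. Then $b_n=(-\psi)^n$ gives
   $\deg\psi\leq d$.

   (3) Write the polynomial as $\pi^aH_1$, with $\pi$ as in (1) and $\pi\nmid H_1$. Its order is at most
   $a+\deg_{Y_2}H_1\leq a+n-ea\leq n$. If $Q$ is not rational, we may number the variables so that $e\geq2$. Order $n$
   then forces $a=0$ and $\deg_{Y_2}H_1=n$. Now apply (1) and (2) with $d=s=1$.
\end{proof}

\subsection{Centers and Their Ranks}

A \emph{germ} is an element $F$, not a $p$th power, of the local ring of a polynomial ring over a field at a point.
Let $\m$ be the maximal ideal and $\kappa$ the residue field. Put
\[
   \omega=\omega(F)=\max_\Phi\ \ord(F-\Phi^p).
\]
This is finite, because some derivation does not kill $F$. The initial form of $F-\Phi^p$, for $\Phi$ attaining the
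maximum, is the \emph{tangent form} of $F$. It is not a $p$th power, and it is well defined up to $\sim$.

Until Proposition~\ref{P:line} there are two variables. Put $n=n(F)=\omega$ if the tangent form lies in
$\kappa[Y_1^p,Y_2^p]$, and $n=\omega-1$ otherwise. Thus $n=0$ if and only if $\omega\leq1$, and
\begin{equation}\label{E:order}
   \ord DF\geq n(F)\quad\text{for every derivation $D$.}
\end{equation}
We sort the germs with $n\geq1$ into five \emph{types}, according to the shape the tangent form takes, up to $\sim$,
in suitable linear coordinates. The first three types come with a pair of integers $(\alpha,m)$.
\[
   \begin{array}{c|l|c}
      \text{type} & \text{tangent form} & (\alpha,m)\\ \hline
      \tA & cY_2^{n+1}\quad(\text{so }p\nmid n+1) & (0,n+1)\\
      \tB & cY_1Y_2^n\quad\text{with }p\mid n & (1,n)\\
      \tC & cY_2^n\quad(\text{so }p\mid n\text{ and }c\notin\kappa^p) & (0,n)\\
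      \tO_1 & \text{any other, with }\omega=n+1 & \\
      \tO_0 & \text{any other, with }\omega=n &
   \end{array}
\]

\begin{defn}\label{D:center}
   Let $F$ have type $\tA$, $\tB$ or $\tC$. A \emph{center} of $F$ consists of parameters $y_1,y_2$, an element
   $\Phi$, and a rational \emph{slope} $d>1$, such that $F-\Phi^p$ has order at least $E=\alpha+md$ when $y_1$ has
   weight $1$ and $y_2$ has weight $d$. The \emph{form} of the center is the weighted initial form
   \[
      G_0=cY_1^\alpha Y_2^m+\sum_{i=1}^m\gamma_iY_1^{\alpha+id}Y_2^{m-i}\in\kappa[Y_1,Y_2],
   \]
   where $\gamma_i=0$ unless $id\in\Z$. We call a term \emph{essential} if it is not a $p$th power. The first term is
   essential, by the definition of the types. The center is \emph{proper} if there is no relation
   $G_0\sim c'Y_1^\alpha(Y_2-\gamma Y_1^d)^m$, with $\gamma=0$ understood when $d\notin\Z$.

   If $F$ has type $\tO_0$ or $\tO_1$, a center consists of any parameters and any $\Phi$ attaining $\omega$. We put
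   $d=1$ and $E=\omega$, let $G_0$ be the tangent form, and call the center proper.
\end{defn}

A germ of type $\tA$, $\tB$ or $\tC$ has centers with $d$ close to $1$, and a center remains a center when its slope is
lowered. We call the germ \emph{unbounded} if it has centers of arbitrarily large slope. Suppose it is not unbounded.
For fixed $y_1,y_2,\Phi$, an expansion of $F-\Phi^p$ shows that the largest possible slope lies in $\frac1{m!}\Z$. So
$F$ has a center of largest slope. This center is proper, for otherwise we could raise the slope after replacing $y_2$
by $y_2-\gamma y_1^d$ and changing $\Phi$. The form of a proper center has an essential term with $i\geq1$, so its
slope lies in $\frac1{m!}\Z$.

\begin{defn}\label{D:small}
   A proper center of type $\tB$ is \emph{small} if $d\leq3/2$ and its form has an essential term with $1+id<2i$. A
   proper center of type $\tC$ is \emph{small} if $d<2$, or if $d=2$ and $\gamma_1\neq0$.
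\end{defn}

A proper center of type $\tB$ with $d<3/2$ is always small. Indeed, $i\geq1$ and $id\in\Z$ force $i\geq3$, and then
$i(2-d)>1$.

\begin{defn}\label{D:rank}
   We assign a \emph{rank} to each proper center and to each unbounded germ. Ranks are compared first by $n$. For
   equal $n$, the following classes are listed from highest to lowest.
   \begin{enumerate}
      \item Unbounded germs of type $\tA$.
      \item Centers of type $\tA$, ordered by $d$.
      \item Unbounded germs of type $\tB$.
      \item Unbounded germs of type $\tC$.
      \item Centers of types $\tB$ and $\tC$ that are not small, ordered lexicographically by
         $(\lfloor d\rfloor+\alpha,\ \alpha,\ d)$.
      \item Small centers of type $\tB$, ordered by $d$.
      \item Centers of type $\tO_1$.
      \item Small centers of type $\tC$, ordered by $d$.
      \item Centers of type $\tO_0$.
   \end{enumerate}
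   This is a well-ordering. The rank of a germ is the least rank obtained from it in this way. Germs with $n=0$ are
   ranked below all others.
\end{defn}

The next example shows why the order $\omega$ cannot serve as the first entry of the rank.

\begin{xmpl}
   Let $L=\mathbb{F}_2(c)$, $\pi=Y_1^2+c$ and $G=c(Y_2^2+c\pi^2)^2$. For the weights $(1,2)$ the leading form of $G$ is
   $cY_2^4+c^3Y_1^8$, the form of a proper center of type $\tC$ with $\omega=4$. Put $\zeta=Y_2+Y_1\pi$. Then
   $G\sim\pi\zeta^4+\pi^7$. So at the point $(\pi,\zeta)$ the germ $G$ has $\omega=5$. It has a small center of type
   $\tB$ and slope $3/2$, and its rank is lower.
\end{xmpl}

\subsection{Deformations of a Form}

Let $G_0\in L[Y_1,Y_2]$ be the form of a center of slope $d$. A \emph{deformation} of $G_0$ is a polynomial $G$ such
that $G-G_0$ has weighted degree less than $E$. It is not a $p$th power, so it defines a germ at every point $Q$. We
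say $(G,Q)$ is \emph{trivial} if there are $c_0\in L$ and $\varphi\in L[Y_1]$ with $\deg\varphi<d$ such that
\[
   Q=(Y_1-c_0,\ Y_2-\varphi)\qquad\text{and}\qquad G\sim G_0(Y_1-c_0,\ Y_2-\varphi).
\]

\begin{thm}\label{T:deform}
   Let $G$ be a deformation of the form $G_0$ of a center, and let $Q$ be a point. Assume either that the center is
   proper, or that it belongs to an unbounded germ and $Y_1\in Q$.
   \begin{itemize}
      \item[(1)] If $(G,Q)$ is not trivial, then the germ $F'$ of $G$ at $Q$ has lower rank than the center
         (respectively, than the class of the unbounded germ).
      \item[(2)] If $(G_0,Q)$ is trivial, then $Q$ is the origin.
   \end{itemize}
\end{thm}

\begin{proof}
   The symbols $n,\omega,\alpha,m,d$ refer to $G_0$, and $\m$ is the maximal ideal at $Q$.

   \emph{Step 1: types $\tO_0$ and $\tO_1$.} Let $D$ range over $\partial_1,\partial_2$ in type $\tO_1$, and over the
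   derivations of $L$ in type $\tO_0$. Each $DG$ has degree at most $n$, and some $DG_0$ is nonzero. By
   \eqref{E:order} and Lemma~\ref{L:monic}(3), $n(F')\leq n$. We may assume equality.

   The $DG_0$ are not all multiples of the $n$th power of one linear form. For suppose they are, and call that form
   $Y_2$. In type $\tO_0$, every coefficient of $G_0$ other than that of $Y_2^n$ is then a $p$th power, so the type is
   $\tC$. In type $\tO_1$, Euler's identity reads $(n+1)G_0=(c_1Y_1+c_2Y_2)Y_2^n$, where $\partial_jG_0=c_jY_2^n$.
   The right side is nonzero, so $p\nmid n+1$. Applying $\partial_2$ gives $nc_1=0$. So the type is $\tA$ or $\tB$.

   By Lemma~\ref{L:monic}(3), $Q$ is therefore rational. Part (2) also follows, since a form of degree $n$ that has
   order $n$ at a rational point $Q\neq0$ is a multiple of the $n$th power of the linear form vanishing at $Q$.

   Translate $Q$ to the origin. If $\omega(F')\geq\omega$, then $G-G_0$ is a $p$th power and the pair is trivial.
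   Otherwise $G_0$ has type $\tO_1$, $\omega(F')=n$ and $p\mid n$. So $F'$ has type $\tO_0$ or $\tC$, and we are done
   unless it has type $\tC$ and a center of slope $2$. The order condition for such a center involves the ideal
   $(y_2,\m^2)^n$, so we may take linear forms as its parameters. In these coordinates $G_0$ can involve only
   $Y_2^{n+1}$, $Y_1Y_2^n$ and $Y_1^2Y_2^{n-1}$. The last of these occurs, because $G_0$ does not have type $\tA$ or
   $\tB$. Since $p\mid n$, that monomial does not occur in $(Y_2-\gamma Y_1^2)^n$. So the center is proper and small.

   \emph{Step 2: notation for types $\tA$, $\tB$ and $\tC$.} Now
   \[
      G=\sum_{i=0}^ma_i(Y_1)Y_2^{m-i},\qquad\deg a_i\leq\alpha+id.
   \]
   Let $D$ be $\partial_2$ in type $\tA$, $\partial_1$ in type $\tB$, and a derivation of $L$ with $Da_0=1$ in type
   $\tC$. Up to a nonzero constant, $H=DG$ is a polynomial as in Lemma~\ref{L:monic}. So $n(F')\leq n$, and we may
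   again assume equality. Then $Q=(\pi,Y_2-\varphi)$ with $\pi\in L[Y_1]$ monic and irreducible. Let $e=\deg\pi$.

   For any $\varphi\in L[Y_1]$ put $\zeta=Y_2-\varphi$ and write $G=\sum_{i=0}^mh_i(Y_1)\zeta^{m-i}$. Then
   \begin{equation}\label{E:degree}
      \deg h_i\leq\alpha+i\max(d,\deg\varphi).
   \end{equation}
   We have $h_0=a_0$. In types $\tB$ and $\tC$ we also have $h_1=a_1$, since $p\mid m$. If $\deg\varphi<d$, the leading
   form of $G$ in the coordinates $Y_1,\zeta$ is still $G_0$.

   Call $h_i$ \emph{negligible} modulo $\pi^M$ if it is zero modulo $\pi^M$, or if $p\mid m-i$ and it is a $p$th power
   modulo $\pi^M$. For $\alpha'\in\{0,1\}$ and $b\geq1$, say $G$ is \emph{$(\alpha',b)$-admissible} along $\pi$ if, for
   some $\varphi$, every $h_i$ is negligible modulo $\pi^{\lceil\alpha'+ib\rceil}$. This says that $G$ has order at
   least $\alpha'+mb$ up to a $p$th power, when $\pi$ has weight $1$ and $\zeta$ has weight $b$. It depends only on
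   $\varphi$ modulo $\pi^{\lceil b\rceil}$. The definition makes sense for any monic squarefree $\pi$, and by the
   Chinese remainder theorem it can be checked on the prime factors of $\pi$.

   Call a center of $F'$ of slope $b>1$ \emph{transversal} if $y_2\notin(\pi)+\m^2$. This depends only on the tangent
   form of $F'$. For such a center, $y_2$ agrees with a unit times some $Y_2-\varphi$ to any prescribed order, and
   $y_1$ may be replaced by $\pi$. So a transversal center whose type has the pair $(\alpha',m)$ makes $G$
   $(\alpha',b)$-admissible. We record four facts.
   \begin{itemize}
      \item[(a)] \emph{If $F'$ has type $\tA$ or $\tB$, its centers are transversal.} For then $H$ is a multiple of
         $y_2^n$ modulo $\m^{n+1}$, and it is a unit times $\zeta^n$ modulo $\pi$.
      \item[(b)] \emph{If $G_0$ has type $\tB$ or $\tC$, then $F'$ does not have type $\tA$.} This follows from (a),
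         as $G$ has no term in $\zeta^{n+1}$.
      \item[(c)] \emph{If $G_0$ has type $\tC$ and $\pi$ is separable, then $F'$ has type $\tO_0$, or type $\tC$ with
         transversal centers.} For by \eqref{E:separable} the tangent form has the essential term $a_0\zeta^n$.
      \item[(d)] \emph{If $G_0$ has type $\tB$ or $\tC$, and $F'$ has type $\tC$ with centers that are not
         transversal, then $F'$ has a small center.} We may assume $F'$ has a center of slope $2$, so that
         $G\in(\pi,\zeta^2)^n$ up to a $p$th power. Then $a_0$ is a $p$th power modulo $\pi^{\lceil n/2\rceil}$. It is
         not one modulo $\pi^2$, because $Da_0$ is a nonzero constant. So $n=2$, and the form of the center with
         parameters $(\zeta,\pi)$ and slope $2$ contains the term $\zeta^2\pi$. This center is proper and small.
   \end{itemize}

   \emph{Step 3: three claims.} In this step $\pi$ is any monic squarefree polynomial of degree $e$, irreducible or
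   not.

   \emph{Claim 1. If $e=1$ and $G$ is $(\alpha,d)$-admissible, then $(G,Q)$ is trivial.} Reducing $\varphi$ modulo
   $\pi^{\lceil d\rceil}$ makes $\deg\varphi<d$. So $G-G_0(\pi,\zeta)$ consists of the terms of weight less than $E$ in
   $\pi$ and $\zeta$. Admissibility says that these terms are $p$th powers.

   \emph{Claim 2. Let the center be proper of type $\tB$ or $\tC$. Then $G\not\sim a_0\zeta^n$ for every $\varphi$. If
   $G$ is $(0,s)$-admissible for an integer $s\geq1$, then $es\leq d+\alpha$.} If $G\sim a_0\zeta^n$, then $H$ is a
   constant times $\zeta^n$, so $\deg\varphi\leq d$. Taking leading forms then contradicts properness. Now suppose $G$
   is $(0,s)$-admissible and $es>d+\alpha$. Choose $\deg\varphi\leq es-1$. We have $\deg h_1=\deg a_1\leq d+\alpha<es$,
   and \eqref{E:degree} gives $\deg h_i<ies$ for $i\geq2$. So $h_i=0$ when $p\nmid i$. By Lemma~\ref{L:one}(1), $h_i$
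   is a $p$th power when $p\mid i$ and $i>0$. Hence $G\sim a_0\zeta^n$, which we have just excluded.

   \emph{Claim 3. If the center is proper and $e\geq2$, then $G$ is not $(\alpha,d)$-admissible.} Suppose it is, and
   note that $e\lfloor d\rfloor>d$. In type $\tC$ this contradicts Claim~2.

   In type $\tA$, the polynomial $H=\sum(m-i)h_i\zeta^{n-i}$ has order at least $nd$ for the weights $(1,d)$ on
   $(\pi,\zeta)$. By Lemma~\ref{L:monic}(2) with $s=\lfloor d\rfloor$, it is a constant times $(Y_2-\psi)^n$ with
   $\deg\psi\leq d$. Its coefficient of $\zeta^0$ shows that $\pi^{\lceil d\rceil}$ divides $\varphi-\psi$, so we may
   take $\varphi=\psi$. By properness, some $h_i$ with $i\geq1$ has degree exactly $id$ and contributes an essential
   term to the leading form. Here $id\geq2$, as it is an integer greater than $1$. This $h_i$ is not zero modulo
   $\pi^{id}$. If $p\mid m-i$, it is not a $p$th power modulo $\pi^{id}$, by Lemma~\ref{L:one}(2). This is a
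   contradiction.

   In type $\tB$, Claim~2 gives $e\lfloor d\rfloor\leq d+1$, so $e=2$ and $d<2$. We use only that $G$ is
   $(1,1)$-admissible, and we choose $\deg\varphi\leq1<d$. The linear polynomial $a_0$ is a $p$th power modulo $\pi$.
   Differentiating shows that $\pi$ is separable. Some $h_i$ with $i\geq1$ has degree $1+id$ and contributes an
   essential term to $G_0$. Since $d<2$, we have $\deg h_i\leq2i$. So $\pi^{i+1}\nmid h_i$, and therefore $p\mid i$.
   Now $h_i=\Phi^p+\gamma\pi^i$ with $\deg\Phi<2i/p$ and $\gamma\in L\setminus L^p$. As $h_i$ is a $p$th power modulo
   $\pi^{i+1}$, the constant $\gamma$ is a $p$th power modulo $\pi$. This contradicts \eqref{E:separable}.

   We can now prove (2). Let $(G_0,Q)$ be trivial, with $Y_1-c_0\in Q$. If $c_0\neq0$, the center is proper and $G_0$
   is $(\alpha,d)$-admissible along $Y_1(Y_1-c_0)$, contrary to Claim~3. So $c_0=0$. Since $DG_0$ has order $n$ both
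   at $Q$ and at the origin, the two points coincide by Lemma~\ref{L:monic}(1).

   \emph{Step 4: the rank drops.} We return to the irreducible $\pi$ in $Q$ and assume $(G,Q)$ is not trivial. In the
   unbounded case $e=1$. So in all cases, by Claims 1 and~3, $G$ is not $(\alpha,d)$-admissible.

   Suppose $F'$ has the same type as $G_0$ and its centers are transversal. Then it has a proper center of slope less
   than $d$. This center is small if the original one was, so the rank drops. Together with (a), (b), (c) and the
   order of the classes in Definition~\ref{D:rank}, this disposes of type $\tA$, of the unbounded case, and of type
   $\tC$ with $e=1$. Two cases remain, both with a proper center.

   \emph{Type $\tB$.} Types $\tO_0$ and $\tO_1$ and small centers of type $\tC$ have lower rank. By (a), (b) and (d),
   we may therefore assume that $F'$ has type $\tC$ and a transversal center of slope $2$. By Claim~2, $F'$ has a
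   proper center whose slope $d'$ satisfies $\lfloor d'\rfloor\leq\lfloor d\rfloor+1$. So the rank drops, unless the
   original center is small. Suppose it is small. Then Claim~2 gives $2e\leq5/2$, so $e=1$. Thus $G$ is
   $(0,2)$-admissible with $\deg\varphi\leq1<d$. But some $h_i$ has degree $1+id<2i$ and contributes an essential term
   to $G_0$, and this $h_i$ is not negligible modulo $\pi^{2i}$. So this case does not occur.

   \emph{Type $\tC$ with $e\geq2$.} Since $\omega(F')\geq n$, $G$ is $(0,1)$-admissible, and Claim~2 gives
   $d\geq e\geq2$. The coefficient of $\zeta^{n-2}$ in $\partial_2G$ is $-a_1$, so $\pi^2\mid a_1$ by \eqref{E:order}.
   Hence $\deg a_1\neq2$, and the center is not small. By (b) and (d), it remains only to treat $F'$ of type $\tB$. By
   (a) and Claim~2, $F'$ has a proper center whose slope $d'$ satisfies $\lfloor d'\rfloor\leq d/2$. If $d\geq3$, then
   $\lfloor d'\rfloor+1<\lfloor d\rfloor$ and the rank drops.

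   Finally let $d<3$. Then $e=2$, and $\pi$ is inseparable by (c), so $p=2$. We show that $F'$ has a small center. We
   may assume it has a center of slope $3/2$. Then $G$ is $(1,3/2)$-admissible with $\deg\varphi\leq3$, and
   $\deg h_i\leq3i$ by \eqref{E:degree}. So $h_i=0$ for odd $i$. By Claim~2, $h_i$ is not a square for some even $i>0$.
   If this $h_i$ is a square modulo $\pi^M$, then Lemma~\ref{L:one}(1) gives
   \[
      2(M-1)\leq4\lfloor M/2\rfloor\leq3i.
   \]
   So the largest such $M$ is exactly $1+3i/2$, and $i\neq2$. The center with parameters $(\pi,\zeta)$ and slope $3/2$
   thus has an essential term with $i\geq4$. It is proper because its slope is not an integer, and it is small because
   $1+3i/2<2i$.
\end{proof}

In one variable we define the rank of a germ to be $\omega$. A center consists of a parameter and a $\Phi$ attaining
$\omega$, with $d=1$, $E=\omega$ and $G_0=cY^\omega$. The pair $(G,Q)$ is trivial if $Q=(Y-c_0)$ and
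$G\sim G_0(Y-c_0)$.

\begin{prop}\label{P:line}
   Both conclusions of Theorem~\ref{T:deform} hold in one variable when $\omega\geq2$.
\end{prop}

\begin{proof}
   Let $Q=(\pi)$, and suppose $G$ is a $p$th power modulo $\pi^\omega$. By Lemma~\ref{L:one}(2), $\pi$ is linear, and
   then $(G,Q)$ is trivial. For (2), apply the same lemma with $Y(Y-c_0)$ in place of $\pi$.
\end{proof}

\section{Local Uniformization}\label{S:lu}

\subsection{Purely Inseparable Extensions of Degree $p$}\label{S:degree_p}

A valuation extends uniquely to a finite purely inseparable extension, with the same $\Gamma_\Q$ and the same
$\delta$.

\begin{thm}\label{T:degree_p}
   Let $\nu$ have rank one and $\delta\leq2$, and let $K'/K$ be purely inseparable of degree $p$. Every chart of $K$ is
   followed by a chart of $K'$.
\end{thm}

\begin{proof}
   We consider pairs $(S,f)$, where $S$ is a chart of $K$ following the given one and $f\in S$ has a $p$th root in
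   $K'[\Lambda]$ but not in $K[\Lambda]$. Such pairs exist: if $K'=K(g^{1/p})$ and $g=a/b$ with $a,b\in S$, take
   $f=ab^{p-1}$. We may replace $f$ by $f-\Phi^p$, and we may replace $(S,f)$ by the pair $(S',f')$ of
   Lemma~\ref{L:blowup}.

   \emph{A bound.} Some derivation $D$ of $K[\Lambda]$ has $Df\neq0$. Since $S$ is finitely generated over $S^p$, we
   may clear denominators and assume $D(S)\subseteq S$. For every $\Phi\in S$ and every monomial valuation $v$ as in
   Lemma~\ref{L:blowup}, the inequality $\nu\geq v$ and \eqref{E:leibniz} give
   \begin{equation}\label{E:bound}
      v(f-\Phi^p)\leq C+\max_jb_j,\qquad\text{where }C=\nu(Df)+\max_i\nu(x_i).
   \end{equation}
   (For $\delta=0$, omit the term $\max_jb_j$.) The constant $C$ does not depend on $\Phi$ or on the parameters $y$.

   \emph{The start.} Fix one such $v$. Its values on $S$ form a discrete set, so by \eqref{E:bound} we may subtract a
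   $p$th power to make $v(f)$ as large as possible. The initial form of $f$ is then not a $p$th power. After applying
   Lemma~\ref{L:blowup}, the image $F$ of $f$ in the fiber is a germ. From now on we consider only pairs with this
   property, and we choose one for which $F$ has least rank.

   \emph{The end.} Suppose $\omega(F)\leq1$, which is automatic if $\delta=0$. Subtract a $p$th power so that
   $\ord F=\omega(F)$, and let $z=f^{1/p}$. The ring $S[z]$ is local and finite over $S$, with fraction field
   $K'[\Lambda]$. If $\omega(F)=0$, the residue of $f$ is not a $p$th power, so $(x,y)$ generates the maximal ideal of
   $S[z]$. If $\omega(F)=1$, we may take $y_1=f$, and we get generators by replacing $y_1$ with $z$. In both cases
   $S[z]$ is the required chart.

   \emph{The descent.} Suppose $\omega(F)\geq2$. We will find a pair of lower rank, which is a contradiction. We write
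   the argument for $\delta=2$; for $\delta=1$, delete $y_2$ and use Proposition~\ref{P:line}.

   If the rank of $F$ is that of a proper center, choose that center. Otherwise $F$ is unbounded, and we choose a
   center of slope $d>C/\nu(\m)$, where $\nu(\m)>0$ is the least value on the maximal ideal of $S$. In either case
   $E\geq2d$. Lift the parameters of the center and its element $\Phi$ to $S$, and replace $f$ by $f-\Phi^p$. Write
   $|w|=w_1+dw_2$. In an expansion of $f$, the terms $x^uy^w$ with $u=0$ have $|w|\geq E$, and those among them with
   $|w|=E$ give the form $G_0$. Let $\lambda>0$ be the least of the numbers
   \begin{equation}\label{E:lambda}
      \nu(y_1),\qquad\frac{\nu(y_2)}{d},\qquad
      \frac{\langle u,\nu(x)\rangle}{E-|w|}\quad\text{for the terms $x^uy^w$ with $|w|<E$}.
   \end{equation}
   Apply Lemma~\ref{L:blowup} with $(b_1,b_2)=(\lambda,d\lambda)$. We have $v(f)=E\lambda$, and the image of $f'$ in
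   the new fiber $L[Y_1,Y_2]_Q$ is a deformation $G$ of $G_0$. By \eqref{E:bound} and $E\geq2d$,
   \begin{equation}\label{E:small}
      \lambda\leq C/d.
   \end{equation}
   In the unbounded case this gives $\lambda<\nu(y_1)$, so $Y_1\in Q$.

   Passing from $\kappa$ to $L=\kappa[\tau^{\pm1}]$ does not affect the type of $G_0$, its essential terms, or its
   properness. Indeed, by Lemma~\ref{L:blowup}(4), the changes of coordinates and the $p$th roots that occur in these
   definitions cannot involve $\tau$. So Theorem~\ref{T:deform} applies. If $(G,Q)$ is not trivial, then $(S',f')$ has
   lower rank, as desired.

   Suppose $(G,Q)$ is trivial. If $\lambda$ were less than all the numbers of the third kind in \eqref{E:lambda}, we
   would have $G=G_0$, and $Q$ would not be the origin. Theorem~\ref{T:deform}(2) excludes this. Hence
   \begin{equation}\label{E:discrete}
      \lambda=\langle\beta,\nu(x)\rangle,\qquad\beta=\frac{u}{E-|w|},\qquad0\neq u\in\N^r,\quad|w|<E.
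   \end{equation}
   Write $Q=(Y_1-c_0,Y_2-\varphi)$ and $G=G_0(Y_1-c_0,Y_2-\varphi)+\Psi^p$. The polynomials $c_0$, $\varphi$ and $\Psi$
   have weighted degree less than $E'$, where $E'$ is $1$, $d$ and $E/p$ respectively. By Lemma~\ref{L:blowup}(4), each
   of their terms has the shape $\gamma\tau^{u'}Y^{w'}$ with $\gamma\in\kappa$ and $u'=(E'-|w'|)\beta$. By
   \eqref{E:discrete}, $u'$ is a nonzero element of $\N^r$. So we can lift the term to $\tilde\gamma x^{u'}y^{w'}\in(x)S$.
   In this way we get lifts $\tilde c_0,\tilde\varphi,\tilde\Psi\in(x)S$.

   We now discard $S'$. Inside $S$, we replace $y_1$, $y_2$ and $f$ by
   \[
      y_1-\tilde c_0,\qquad y_2-\tilde\varphi,\qquad f-\tilde\Psi^p.
   \]
   Nothing changes in the fiber, so we keep the same center. The valuation $v$ is monomial in the new parameters, with
   the same weights, and the new $f$ has initial form exactly $G_0$. Moreover the new parameters have values greater
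   than $\lambda$ and $d\lambda$, because $Y_1-c_0$ and $Y_2-\varphi$ lie in $Q$. So all the numbers \eqref{E:lambda}
   for the new data exceed $\lambda$.

   Repeat the construction with the new data. By \eqref{E:small} and \eqref{E:discrete}, the values of $\lambda$ at
   which a trivial pair occurs lie in a finite set, since the $\nu(x_i)$ are positive. They increase strictly. So we
   eventually reach a pair $(G,Q)$ that is not trivial.
\end{proof}

\subsection{Valuations of Rank One}

In rank one we also obtain the monomial form of local uniformization.

\begin{thm}\label{T:rank_one}
   Let $\nu$ have rank one and $\delta\leq2$, and let $\Sigma$ be a finite set of nonzero elements of $\O_\nu$. There
   is a regular local ring, essentially of finite type over $k$, with fraction field $K$ and dominated by $\O_\nu$, in
   which every element of $\Sigma$ is a unit times a monomial in one regular system of parameters.
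\end{thm}

\begin{proof}
   Enlarge $\Sigma$ so that its values span $\Gamma_\Q$ and its residues include a transcendence basis of $k\nu$ over
   $k$. Let $l$, $\widetilde K$ and $R$ be as in Theorem~\ref{T:temkin}. Choose a power $q$ of $p$ with $l^q\subseteq k$
   and $\widetilde K^q\subseteq K$. Since $[k:k^p]<\infty$, the extensions $k/l^q$ and $K/\widetilde K^q$ are finite
   and purely inseparable. We take $l^q$ as the ground field.

   The ring $R^q\cong R$ is regular, with fraction field $\widetilde K^q$. The residue field of $\nu$ is algebraic over
   that of $R^q$, so $\dim R^q=r+\delta$. The values of its parameters span $\Gamma_\Q$. Call $r$ parameters with
   independent values $x$, and call the others $y$. This makes $R^q$ a chart of $\widetilde K^q$, with $\Lambda=0$.
   Apply Lemma~\ref{L:blowup} with $b_j=\nu(y_j)$ and $f=1$. In the resulting chart, $g^q$ is a unit times a monomial
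   in $x'$ for each $g\in\Sigma$.

   The extension $K/\widetilde K^q$ is a tower of extensions of degree $p$. So Theorem~\ref{T:degree_p} gives a chart
   of $K$ with the same property. Proposition~\ref{P:descent} then gives a regular local ring with fraction field $K$,
   dominated by $\O_\nu$, in which each $g^q$ is a unit times a monomial. This ring is normal, so it contains $k$ and
   $\Sigma$. It is factorial, so each $g\in\Sigma$ is a unit times a monomial.
\end{proof}

\subsection{Valuations of Arbitrary Rank}

We follow~\cite{NS14}, checking that the reduction respects the bound on $\delta$. Rings are no longer graded.

\begin{proof}[Proof of the Main Theorem]
   We use induction on $\trdeg_kK$. The case of the trivial valuation is clear. Otherwise $\nu$ is composed of a
   valuation $\nu_1$ of rank one and a valuation $\nu_2$, possibly trivial, of $k\nu_1$. Rational ranks add in a
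   composition, so $\delta(\nu)=\delta(\nu_1)+\delta(\nu_2)$. Abhyankar's inequality shows that both summands are
   nonnegative, and that restricting $\nu_2$ to a subfield does not increase $\delta$. So Theorem~\ref{T:rank_one}
   applies to $\nu_1$, and the induction hypothesis applies to $\nu_2$ on each finitely generated subfield of $k\nu_1$.
   In any subring of $\O_{\nu_1}$, let $\p$ denote the center of $\nu_1$.

   Let $\Sigma\subset\O_\nu$ be finite. There is a finitely generated algebra $B\subseteq\O_{\nu_1}$ with fraction
   field $K$, with $\Sigma$ among its generators, such that $B_\p$ is regular. A generator outside $\O_\nu$ is a unit
   of $B_\p$, and its inverse lies in $\O_\nu$. Replacing such generators by their inverses, we may assume
   $B\subseteq\O_\nu$. By induction, adjoining finitely many fractions in $\O_{\nu_2}$ makes $B/\p$ regular at the
   center of $\nu_2$. Lift these fractions to $B_\p$ and adjoin them to $B$. They lie in $\O_\nu$, and $B_\p$ does not
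   change. Let $R$ be the localization of $B$ at the center of $\nu$. Now $R_\p$ and $R/\p$ are regular.

   Choose $t_1,\ldots,t_s\in\p$ forming a regular system of parameters of $R_\p$, and choose $a\in R\setminus\p$ with
   $a\p\subseteq(t_1,\ldots,t_s)$. The $t_i/a$ have positive value for $\nu_1$, so they lie in $\O_\nu$. Let $R'$ be
   the localization of $R[t_1/a,\ldots,t_s/a]$ at the center of $\nu$. The center of $\nu_1$ in $R'$ has height $s$, is
   generated by the $t_i/a$, and has quotient $R/\p$. So the maximal ideal of $R'$ is generated by $s+\dim R/\p$
   elements, and $\dim R'\geq s+\dim R/\p$. Therefore $R'$ is regular, and it contains $\Sigma$.
\end{proof}

\end{document}
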